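# Minimum Fill-In Is Tractable for Bounded Treewidth and NP-Hard on Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Minimum Fill-In the task is to make a graph chordal by inserting as few edges as possible. Equivalently, one orders a symmetric matrix so that its Cholesky factor is as sparse as possible. We determine the complexity of this problem on two basic families of sparse graphs. First, we solve it in time $2^{O(\mathrm{tw}^5)}\cdot n$ on $n$-vertex graphs of treewidth $\mathrm{tw}$. Second, we prove that it is NP-hard on planar graphs, and even on induced subgraphs of the square grid. The hardness proof is a Turing reduction that compares the optima of two graphs. It also shows that, assuming the Exponential Time Hypothesis, one cannot decide in time $2^{o(\sqrt p)}n^{O(1)}$ whether $p$ new edges suffice. Hence the algorithm of Fomin and Villanger is optimal up to the logarithmic factor in its exponent.

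## 1 Introduction

Many NP-hard problems become easy on graphs of small treewidth. When a solution is a set of vertices or edges, Courcelle's Theorem usually gives a linear-time algorithm, and what remains is to find the right dependence on the treewidth [10]. Włodarczyk [24] did this for making a graph chordal by deleting vertices. His running time $2^{O(\mathrm{tw})}\cdot n$ is optimal under the Exponential Time Hypothesis (ETH), and he raised the corresponding question for deleting edges.

The third kind of modification, inserting edges, is different in nature. A solution is a set of non-edges, which may join vertices that lie far apart in the tree decomposition. Courcelle's Theorem does not apply directly, and even polynomial-time solvability is in question.

**Minimum Fill-In.** A *triangulation* of a graph $G$ is a chordal supergraph on the same vertex set. Minimum Fill-In asks for a triangulation with the fewest edges. It models the choice of a pivot order in sparse Gaussian elimination, where the inserted edges are the zero entries that become non-zero [22]. Yannakakis [25] proved the problem NP-complete in 1981.

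His instances are dense, whereas the matrices that motivate the problem are sparse and often come from two-dimensional meshes. Nested dissection was invented for grids [13] and extended to planar graphs [19], where it yields $O(n\log n)$ edges. The planar problem also has a linear kernel and a logarithmic approximation [11]. To the best of our knowledge, it has remained open whether an optimal solution can be found in polynomial time on planar graphs, or on graphs of any fixed treewidth.

**Our results.** We answer both questions. The answer for treewidth is positive.

**Theorem 1.1.** *A minimum triangulation of an $n$-vertex graph of treewidth $\mathrm{tw}$ can be computed in time $2^{O(\mathrm{tw}^5)}\cdot n$.*

The answer for planar graphs is negative, already for the sparsity patterns of the five-point stencil on a domain with holes.

**Theorem 1.2.** *Minimum Fill-In is NP-hard under polynomial-time Turing reductions on planar graphs of maximum degree 4, and even on induced subgraphs of the square grid. The same holds for minimizing the operation count of the Cholesky factorization.*

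So there is no polynomial-time algorithm on these graphs unless $\mathrm P=\mathrm{NP}$. The reduction asks for the optima of two graphs, and we do not obtain a many-one reduction. The construction has linear size, which gives the following bounds.

**Theorem 1.3.** *Assuming ETH, Minimum Fill-In cannot be solved*

1. *in time $2^{o(\sqrt n)}$ on planar graphs of maximum degree 4, or*
2. *in time $2^{o(n)}$ on graphs of maximum degree 4.*

*In particular, it cannot be solved in time $2^{o(\mathrm{tw})}n^{O(1)}$, nor in time $2^{o(\sqrt p)}n^{O(1)}$, where $p$ is the number of inserted edges.*

**Related work.** Kaplan, Shamir and Tarjan [16] showed that the problem is fixed-parameter tractable in $p$. Fomin and Villanger [12] reached the running time $2^{O(\sqrt p\log p)}+n^{O(1)}$. On planar graphs this is $2^{O(\sqrt n\log^{3/2}n)}$, so Theorem 1.3(1) is nearly tight. Bliznets et al. [4] excluded time $2^{o(\sqrt p)}n^{O(1)}$ under a hypothesis on approximating Minimum Bisection. From ETH alone, Cao and Sandeep [9] excluded the exponents $n^{1-\delta}$ and $p^{1/2-\delta}$ for every $\delta>0$. Theorem 1.3 removes this loss.

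The problem is polynomial on classes with polynomially many minimal separators [8], but graphs of treewidth two can already have exponentially many. Approximation algorithms were given in [1, 21]. Minimizing the operation count is NP-hard on general graphs [20]. For the width of a triangulation, rather than its size, the counterpart of Theorem 1.1 is due to Bodlaender and Kloks [5].

**Organization of the paper.** Section 2 outlines the arguments and Section 3 fixes the notation. We prove Theorem 1.1 in Section 4, and Theorems 1.2 and 1.3 in Section 5. Section 6 lists open problems.

## 2 Techniques

**Bounded treewidth.** Fix a tree decomposition of width $k$. We show that some minimum triangulation has a decomposition over the *same tree*, obtained by enlarging each bag to size $O(k^4)$.

The first step is that all cliques of a minimum triangulation have size $O(k)$. A larger clique could be split along a small separator, and a suitably minimal separator does no harm elsewhere. This adapts the splitting argument of Bellenbaum and Diestel [2] and Korhonen [17].

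The second step is that some optimal elimination tree switches between the two sides of each bag only $O(k^3)$ times on the way from the bag to the root. Here we follow the Dealternation and Conflict Lemmas of Bojańczyk and Pilipczuk [7], which recast the ideas of [5]. Their lemmas concern width, so we give a direct proof for the number of edges.

A dynamic program then guesses the additional bag vertices as anonymous placeholders. It tests chordality by the condensation operation of Jansen, de Kroon and Włodarczyk [15], as in [24].

**Planar graphs.** By Theorem 1.1, hard instances have large treewidth. This is an obstacle, because we have no way to compute the optimum of a planar graph of large treewidth. We avoid it by building two graphs in which the unknown part of the optimum is the same, and subtracting.

Both graphs are nearly 4-connected. Eliminating a vertex costs at least 4, with one exception: a vertex of degree 3 costs 3 if it is eliminated before its neighbors. The exceptions form an independent set. For every such independent set, we can continue at cost 4 per vertex until only a fixed graph $M$ is left. Conversely, $M$ is a minor of every triangulation. Hence the optimum equals the optimum for $M$, plus a known number, minus the independence number of the subgraph induced by the vertices of degree 3.

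The graph $M$ is not planar in general. We simulate its crossings by wheels with four spokes: a triangulation must contain one diagonal of the rim, and contracting a spoke supplies the other. This is related to the safety of almost-clique separators for treewidth [6].

## 3 Preliminaries

Graphs are simple unless called multigraphs. For a vertex set $D$, we write $N(D)$ for its set of neighbors outside $D$, and $N[D]=D\cup N(D)$. A vertex set is *connected* if it induces a connected subgraph. The independence number of $G$ is $\alpha(G)$.

**Elimination orderings.** Let $\sigma$ be an ordering of $V(G)$. Let $D^G_\sigma(v)$ be the component of $v$ in the subgraph induced by $v$ and the earlier vertices. The *cost* of $v$ is
$$d^G_\sigma(v)=|N(D^G_\sigma(v))|.$$
We omit $G$ when it is clear. All vertices of $N(D_\sigma(v))$ come after $v$, and adding edges to $G$ cannot decrease any cost. The graph $G_\sigma$ joins each $v$ to all of $N(D_\sigma(v))$. An ordering is *perfect* for a graph if the later neighbors of each vertex form a clique.

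**Lemma 3.1** ([3, 22]).

1. *$G_\sigma$ is a triangulation of $G$ with $\sum_v d_\sigma(v)$ edges, and $\sigma$ is perfect for it.*
2. *If $\sigma$ is perfect for a triangulation $H$ of $G$, then $G_\sigma\subseteq H_\sigma=H$.*
3. *Every clique of a chordal graph is a suffix of some perfect ordering.*

For a strictly increasing function $\varphi\colon\mathbb N\to\mathbb N$, let
$$\mu_\varphi(G)=\min_\sigma\sum_v\varphi(d_\sigma(v)).$$
For $\varphi(d)=d$ this is the number of edges of a minimum triangulation. For $\varphi(d)=(d+1)^2$ it is the minimum operation count [20].

All perfect orderings of a chordal graph have the same multiset of costs. Indeed, for every $j\ge0$ the sum $\sum_v\binom{d_\sigma(v)}{j}$ counts the cliques of size $j+1$.

An *elimination tree* of a connected graph $G$ is a rooted tree on $V(G)$ with two properties. Every edge of $G$ joins an ancestor to a descendant, and the set $D_v$ of descendants of $v$, including $v$, is connected in $G$ for every $v$. For each $\sigma$, the sets $D_\sigma(v)$ are the sets $D_v$ of an elimination tree. Conversely, every elimination tree arises in this way, from any ordering that lists children before parents. We write $d(v)=|N(D_v)|$ and call $\sum_v d(v)$ the cost of the tree.

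**Tree decompositions.** We use nice tree decompositions $(\mathbb T,\chi)$, as in [10, Chapter 7]. They are rooted, each node has at most two children, and a node with two children has the same bag as both. We write $V_t$ for the union of the bags in the subtree of $t$. A nice decomposition of width $O(\mathrm{tw})$ with $O(\mathrm{tw}\cdot n)$ nodes can be found in time $2^{O(\mathrm{tw})}n$ [17].

**Lemma 3.2** ([10, Chapter 7]). *Let $G$ have treewidth at most $k$ and let $W\subseteq V(G)$. There is a partition $(C_1,S,C_2)$ of $V(G)$ with no edge between $C_1$ and $C_2$, such that $|S|\le k+1$ and $|C_i\cap W|\le\frac23|W|$ for $i=1,2$.*

**Boundaried graphs.** Graphs $J$ and $Z$ are *glued along* $Y$ if $V(J)\cap V(Z)=Y$ and $J[Y]=Z[Y]$. The graph $\mathrm{Condense}(J,Y)$ is obtained from $J$ by contracting each component of $J-Y$ to a vertex, and deleting those new vertices whose neighborhood is a clique. This operation preserves chordality.

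**Lemma 3.3.** *Let $J$ and $Z$ be glued along $Y$, and let $\widehat J=\mathrm{Condense}(J,Y)$.*

1. *If $J$ is chordal, then $\widehat J$ has at most $2|Y|$ vertices.*
2. *If $J$ and $Z$ are chordal, then $J\cup Z$ is chordal if and only if $\widehat J\cup Z$ is.*
3. *For every $Y'\subseteq V(Z)$, the graphs $J\cup Z$ and $\widehat J\cup Z$ have the same condensation with respect to $Y'$.*

*Proof.* Parts 1 and 2 are Lemmas 5.53 and 5.57 in the full version of [15]; see also [24, Section 4]. For part 3, contracting a component of $J-Y$ clearly does not affect the outcome. Consider a contracted vertex $x$ whose neighborhood is a clique. If this clique lies in $Y'$, then $x$ is deleted in either case. Otherwise, deleting $x$ keeps its component outside $Y'$ connected and does not change the neighborhood of that component. ∎

## 4 Bounded Treewidth

Components can be triangulated separately, so let $G$ be connected. Fix a nice tree decomposition $(\mathbb T,\chi)$ of width $k\ge1$, and put $w=8(k+1)$.

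**Cliques in minimum triangulations.**

**Lemma 4.1.** *Every clique of a minimum triangulation $H$ of $G$ has fewer than $w$ vertices.*

*Proof.* Put $q=k+1$, and suppose that $H$ has a clique $W$ of size $m\ge8q$. Let $\sigma$ be a perfect ordering of $H$ that ends with $W$. Since $H$ is minimum, $G_\sigma=H$. Choose a partition $(C_1,S,C_2)$ as in Lemma 3.2 with $|S|$ smallest possible. Let $\sigma'$ be obtained from $\sigma$ by moving $S$ to the end.

We first show that $d_{\sigma'}(v)\le d_\sigma(v)$ for $v\notin W\cup S$. Assume $v\in C_1$, and let $D=D_\sigma(v)$, so that $D\cap W=\emptyset$. The set $D_{\sigma'}(v)$ lies in $D\cap C_1$. Its neighbors come after $v$ in $\sigma'$ and are not in $C_2$, so they belong to $(N(D)\setminus C_2)\cup(D\cap S)$. Now consider the partition
$$\big(C_1\cup D,\ \ (S\setminus D)\cup(N(D)\cap C_2),\ \ C_2\setminus N[D]\big).$$
No edge joins its outer parts, and each of them contains at most $2m/3$ vertices of $W$. The choice of $S$ gives $|D\cap S|\le|N(D)\cap C_2|$, and hence $d_{\sigma'}(v)\le|N(D)|$.

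It remains to compare the costs of $W\cup S$. Under $\sigma$ they sum to at least $\binom m2$. Under $\sigma'$ these vertices come last, and $G_{\sigma'}$ has no edge between $C_1$ and $C_2$. Writing $m_i=|C_i\cap W|$, their total cost is at most
$$\binom m2-m_1m_2+qm+\binom q2 .$$
Since $m_1+m_2\ge m-q$ and $m_i\le2m/3$, we have
$$m_1m_2\ \ge\ \frac{2m}3\Big(\frac m3-q\Big)\ \ge\ \frac{10}9\,qm\ >\ qm+\binom q2 .$$
So $G_{\sigma'}$ has fewer edges than $H$, a contradiction. ∎

**Alternation.** For a vertex $v$, let $\lambda(v)$ be the topmost node whose bag contains $v$. Among the elimination trees of minimum cost, choose a tree $F$ that minimizes
$$\Phi(F)=\sum_{v\text{ non-root}}\mathrm{dist}_{\mathbb T}\big(\lambda(v),\lambda(\mathrm{parent}_F(v))\big).$$
By Lemma 4.1, $d(v)<w$ for all $v$.

Fix a node $t$, and let $X=\chi(t)$, $A=V_t\setminus X$ and $B=V(G)\setminus V_t$. We call $A$ and $B$ the *sides* of $t$. No edge joins them, so a connected set that avoids $X$ lies in one side.

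The *spine* consists of the vertices $v$ with $D_v\cap X\ne\emptyset$. It is a subtree of $F$ whose leaves lie in $X$. A spine vertex $v$ is *special* if

- $v\in X$, or
- $v$ has at least two children on the spine, or
- $v$ has a unique child $c$ on the spine and $N(D_v)\cap X\ne N(D_c)\cap X$.

The non-special spine vertices form vertical paths, and we call the maximal ones *stretches*. A *run* is a maximal subpath of a stretch that lies in one side.

**Lemma 4.2.** *There are $O(k^2)$ special vertices and $O(k^3)$ runs.*

*Proof.* At most $2|X|$ vertices are special for one of the first two reasons. Removing them leaves at most $2|X|$ vertical paths of the spine. Going up such a path, $D_v\cap X$ stays the same, so $N(D_v)\cap X$ can only grow. Thus each path contains at most $|X|$ further special vertices. Every stretch lies directly above its own special vertex, so there are $O(k^2)$ stretches. It suffices to show that each has $O(k)$ runs.

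For a vertex $v$ of a stretch, with spine child $c$, let $P_v=D_v\setminus D_c$. This set is connected and avoids $X$, so it lies in the side of $v$. For a run $R$, let $\Delta(R)$ be the cost of its top vertex minus the cost of the spine vertex directly below $R$. Call a run *inner* if it is neither the first nor the last run of its stretch.

**Claim.** *If an inner run $R$ lies directly below an inner run $R'$ and $\Delta(R)\ge0$, then $\Delta(R')>0$.*

*Proof of the claim.* Suppose that $\Delta(R)\ge0\ge\Delta(R')$. Read upwards, the stretch contains
$$y,\ \ \underbrace{r_1,\dots,r_a}_{R},\ \ \underbrace{r'_1,\dots,r'_b}_{R'},\ \ z .$$
Here $y$ lies in the side of $R'$, and $z$ lies in the side of $R$. Let $F'$ be obtained by exchanging $R$ and $R'$ on this path, with each vertex keeping its children outside the spine. Define
$$D(i,j)=D_y\cup P_{r_1}\cup\dots\cup P_{r_i}\cup P_{r'_1}\cup\dots\cup P_{r'_j}.$$
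The descendant set of $r_i$ changes from $D(i,0)$ to $D(i,b)$. That of $r'_j$ changes from $D(a,j)$ to $D(0,j)$. No other descendant set changes.

Only pairs of vertices from opposite sides change their relation in the tree, so every edge still joins an ancestor to a descendant. Each $r_i$ has a neighbor in $D(i-1,0)$. Each $r'_j$ has a neighbor in $D(a,j-1)$, and this neighbor lies in $D(0,j-1)$ because there are no edges between the sides. Hence the new descendant sets are connected, and $F'$ is an elimination tree.

No vertex of $R\cup R'$ is special, so $N(D(i,j))\cap X$ is the same for $(0,0)$ and $(a,b)$, and therefore for all $(i,j)$. The neighbors of $D(i,j)$ in the side of $R$ depend only on $i$. Those in the side of $R'$ depend only on $j$. So the exchange adds $\Delta(R')$ to the cost of each $r_i$, and subtracts $\Delta(R)$ from the cost of each $r'_j$. Thus $F'$ also has minimum cost.

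The exchange replaces the tree edges $yr_1$, $r_ar'_1$, $r'_bz$ by $yr'_1$, $r'_br_1$, $r_az$. Each old edge joins $A$ to $B$, so its path in $\mathbb T$ passes through $t$. Their contribution to $\Phi$ is therefore the sum of the distances from $t$ over the six endpoints. The new edges have the same six endpoints, so by the triangle inequality they contribute at most this sum. One new edge has both ends in $B$, and its path avoids $t$. Hence $\Phi(F')<\Phi(F)$, a contradiction. ◁

By the claim, the values of $\Delta$ on the inner runs of a stretch are first negative, then zero at most once, and then positive. All costs lie in $\{0,\dots,w-1\}$, so there are at most $2w$ inner runs. ∎

**Proposition 4.3.** *There is a computable bound $K=O(k^4)$ such that some minimum triangulation $H$ of $G$ has a tree decomposition $(\mathbb T,\chi')$ with $\chi(t)\subseteq\chi'(t)$ and $|\chi'(t)|\le K$ for every node $t$.*

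*Proof.* Let $H$ be the triangulation given by $F$. Its edges are the pairs $vu$ with $u\in N(D_v)$. For a node $t$, let $Z_t$ be the set of vertices $u\notin\chi(t)$ such that $u\in N(D_v)$ for some vertex $v$ outside the side of $u$.

We claim that $|Z_t|=O(k^4)$. Take such a pair $u,v$, and assume by symmetry that $u\in A$. The connected set $D_v$ contains $v\notin A$ and a neighbor of $u$, so it meets $X$. Thus $v$ lies on the spine. If $v$ is not special, then it belongs to a run in $B$. The vertex $u$ is an ancestor of $v$ outside this run, so $u\in N(D_{v'})$ for the top vertex $v'$ of the run. Hence $Z_t$ is covered by the sets $N(D_x)$, where $x$ is a special vertex or the top of a run. By Lemma 4.2 there are $O(k^3)$ such sets, each of size less than $w$.

For each vertex $u$, let $\mathbb T_u$ be the smallest subtree of $\mathbb T$ that contains all nodes with $u$ in their bag, and all nodes $\lambda(v)$ with $u\in N(D_v)$. Put $\chi'(t)=\{u:t\in\mathbb T_u\}$. This is a tree decomposition of $H$, because the edge $vu$ is covered at $\lambda(v)$.

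Let $u\in\chi'(t)\setminus\chi(t)$. There is then a vertex $v$ with $u\in N(D_v)$ such that either $v\in\chi(t)$, or $u$ and $v$ occur in different components of $\mathbb T-t$. It follows that $u\in Z_t$, unless the two components contain two children of $t$. In that case $u\in Z_{t'}$ for a child $t'$, since $\chi(t')=\chi(t)$. So $|\chi'(t)|=O(k^4)$. ∎

### 4.1 Dynamic programming

We do not know $\chi'$, so we represent the vertices of $\chi'(t)\setminus V_t$ by placeholders.

**States.** A *partial solution* at $t$ is a pair $(J,Y)$ with the following properties.

- The graph $J$ is chordal and contains $G[V_t]$ as a subgraph. The vertices of $V(J)\setminus V_t$ are anonymous and are called *spare*.
- The set $Y\subseteq V(J)$ has size at most $K$ and contains $\chi(t)$ and all spare vertices.

Its *signature* is $\mathrm{Condense}(J,Y)$ with $Y$ and the spare vertices marked, taken up to isomorphisms that fix $\chi(t)$ pointwise. We keep only signatures of clique number at most $w$.

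A chordal graph on $O(K)$ vertices with clique number at most $w$ is described by a perfect ordering and two choices for each vertex: its first later neighbor, and a subset of the later neighbors of that neighbor. So there are $2^{O(K(w+\log K))}=2^{O(k^5)}$ such graphs. By Lemma 3.3(1), the same bound holds for the number of signatures.

**Transitions.** Let $t$ be a node with children $t_i$, of which there are at most two. Let $(J_i,Y_i)$ be partial solutions at the children. A *recipe* consists of

- a chordal graph $Z$ with at most $3K$ vertices and clique number at most $w$,
- an embedding of each $J_i[Y_i]$ into $Z$ as an induced subgraph,
- an injection of $\chi(t)$ into $V(Z)$, and
- a set $Y\subseteq V(Z)$.

Let $J$ be obtained by gluing each $J_i$ to $Z$ along its embedding. The vertices of $J$ receive names from $V_t$ through the graphs $J_i$ and through the injection. The recipe is *valid* if no vertex receives two different names, no name is given to two vertices, and $(J,Y)$ is a partial solution at $t$, with the unnamed vertices as the spare ones.

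**Lemma 4.4.** *The validity of a recipe, the signature of $(J,Y)$, and the number $|E(J)|-\sum_i|E(J_i)|$ can be determined from the recipe and the signatures of the pairs $(J_i,Y_i)$.*

*Proof.* A name in $V_{t_i}\setminus\chi(t_i)$ occurs neither in $\chi(t)$ nor in the subtree of the other child. So the conditions on names can be checked from the marks, as can the conditions on $Y$. Every edge of $G[V_t]$ lies in some $G[V_{t_i}]$ or in $G[\chi(t)]$, and edges of the latter kind are checked in $Z$.

Applying Lemma 3.3(2) to one child at a time, $J$ is chordal if and only if it is chordal with each $J_i$ replaced by its condensation. By Lemma 3.3(3), this replacement also preserves the signature. Finally,
$$|E(J)|-\sum_i|E(J_i)|=|E(Z)|-\sum_i|E(J_i[Y_i])|.\qquad∎$$

*Proof of Theorem 1.1.* We process $\mathbb T$ bottom-up. At each node we try all recipes on all combinations of signatures stored at its children. For each resulting signature we store the smallest number of edges found, with a pointer to the choice that attains it. This takes time $2^{O(k^5)}$ per node. By Lemma 4.4, every entry is realized by a partial solution. At the root, a partial solution without spare vertices is a triangulation of $G$. We return the smallest one by following the pointers.

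To see that it is optimal, take $H$ and $\chi'$ from Proposition 4.3. Let $H_t$ be the subgraph of $H$ induced by the $\chi'$-bags in the subtree of $t$, and regard its vertices outside $V_t$ as spare. Each spare vertex also occurs in a bag outside this subtree, so it lies in $\chi'(t)$. Thus $(H_t,\chi'(t))$ is a partial solution. Its condensation is a minor of $H$, which has treewidth less than $w$ by Lemma 4.1, so its signature is among those we keep.

This partial solution arises from the pairs $(H_{t_i},\chi'(t_i))$ by a valid recipe with $Z=H[\chi'(t)\cup\bigcup_i\chi'(t_i)]$. By induction and Lemma 4.4, its signature is stored at $t$ with value at most $|E(H_t)|$. At the root we obtain a triangulation with at most $|E(H)|$ edges. ∎

## 5 Planar Graphs

Throughout this section, $\varphi$ is a fixed strictly increasing function and $\mu=\mu_\varphi$.

**Expansions.** Let $\Gamma$ be a loopless, 4-regular, 4-edge-connected multigraph, with the edges at each vertex numbered $1,2,3,4$. Let $M$ be its line graph: two edges of $\Gamma$ are adjacent in $M$ if they share an endpoint.

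**Definition 5.1.** An *expansion* of $\Gamma$ is a graph constructed as follows.

1. For each vertex of $\Gamma$ create a *wheel*, consisting of a 4-cycle $c_1c_2c_3c_4$ (the *rim*) and a *hub* adjacent to the whole rim. The wheel has four *arms*, which initially are the one-vertex paths $c_1,\dots,c_4$.
2. At each wheel, add any sequence of *rungs*. To add a rung $(i,i+1)$, with indices modulo 4, append one new vertex to arm $i$ and one to arm $i+1$, and join these two vertices.
3. For each edge of $\Gamma$, join the last vertices of its two corresponding arms. The resulting path between two rim vertices is a *track*.

We write $L$ for the set of endpoints of rungs.

The vertices of $L$ have degree 3, and the wheel vertices have degree 4. The tracks are disjoint induced paths that cover all vertices except the hubs. We identify them with the vertices of $M$.

If $\Gamma$ is drawn in the plane and the numbering follows the cyclic order at each vertex, then every expansion is planar. To see this, draw the arms radially, with each rung further from the hub than the previous ones.

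**Lemma 5.2.** *Let $G$ be an expansion and let $D$ be a connected set with $|N(D)|\le3$. If some wheel vertex lies outside $N[D]$, then $D$ consists of a single vertex of $L$.*

*Proof.* Let $S=N(D)$. We first show that all wheel vertices outside $S$ lie in one component of $G-S$.

Suppose that each wheel stays connected after deleting $S$. Then the assertion holds because $S$ meets at most three tracks and $\Gamma$ is 4-edge-connected. Otherwise, $S$ consists of the hub and two opposite rim vertices of one wheel. The multigraph $\Gamma$ has no cut vertex, since a cut vertex of degree 4 would give an edge cut of size at most 2. So all other wheels lie in one component, and the two remaining rim vertices reach it along their tracks.

The set $D$ is a different component of $G-S$, so $D\subseteq L$. Each track that meets $D$ contains two vertices of $S$. Hence $D$ is a subpath of a single track. It has two neighbors on this track and $|D|$ distinct neighbors along rungs, so $|D|=1$. ∎

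**The optimum of an expansion.** We need a comparison between the costs in a graph and in its minor.

**Lemma 5.3.** *Let $\tau$ be an ordering of a graph $H$, and let $\mathcal B$ be a partition of $V(H)$ into connected sets. Call the last vertex of each part its leader. Let $M'$ be a graph on $\mathcal B$ such that any two adjacent parts are joined by an edge of $H$. Then*
$$\sum_{v\text{ leader}}\varphi(d^H_\tau(v))\ge\mu(M').$$

*Proof.* Let $\rho$ order the parts by their leaders. Consider a part $\beta$ with leader $v$, and put $D=D^H_\tau(v)$. All parts in $D^{M'}_\rho(\beta)$ are contained in $D$. A neighbor of $D^{M'}_\rho(\beta)$ in $M'$ is a connected set that meets $N_H[D]$ and has its leader outside $D$. So it contains a vertex of $N_H(D)$. The parts are disjoint, and hence $d^{M'}_\rho(\beta)\le d^H_\tau(v)$. ∎

**Proposition 5.4.** *Every expansion $G$ of $\Gamma$ satisfies*
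$$\mu(G)=\mu(M)+\varphi(4)\big(|V(G)|-|V(M)|\big)-\big(\varphi(4)-\varphi(3)\big)\,\alpha(G[L]).$$

*Proof. Lower bound.* Let $\sigma$ be an optimal ordering and let $H=G_\sigma$. In each wheel the rim has a chord in $H$. Rename the rim cyclically so that this chord is $c_1c_3$, and add the hub to the track of $c_2$. This gives a partition $\mathcal B$ of $V(G)$ into connected sets indexed by $V(M)$. The four parts at a wheel are pairwise adjacent in $H$: through the rim, through the chord $c_1c_3$, and through the edge from the hub to $c_4$.

Choose one wheel. Its hub together with $c_1,c_3,c_4$ is a clique of $H$ that meets four different parts. Let $\tau$ be a perfect ordering of $H$ that ends with this clique. Its four vertices are then leaders. Since $\sigma$ and $\tau$ are both perfect for $H$,
$$\mu(G)=\sum_v\varphi(d^H_\tau(v)).$$
By Lemma 5.3, the leaders contribute at least $\mu(M)$.

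Let $v$ be a non-leader with $d^H_\tau(v)\le3$. The set $D^G_\tau(v)$ has at most three neighbors in $G$ and avoids the last four vertices. So one of these four wheel vertices lies outside its closed neighborhood. By Lemma 5.2, $D^G_\tau(v)=\{v\}$ and $v\in L$. Thus $v$ has cost exactly 3 and precedes all its neighbors in $G$.

Such vertices form an independent set in $G[L]$. All other non-leaders have cost at least 4, which gives the lower bound.

*Upper bound.* Let $I$ be a maximum independent set of $G[L]$. We build an ordering by eliminating vertices one at a time. We begin with $I$, at cost 3 per vertex, and then the hubs, at cost 4.

For each wheel we now maintain a *front*, which consists of one vertex outside $I$ on each of its four tracks. Initially the front is the rim. The *region* of the wheel consists of its hub and the vertices that precede the front on these tracks, seen from this wheel. We keep the following invariant.

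> The region has been eliminated, no front vertex has been eliminated, and every rung with one end in the region has its other end in the region or in the front.

The invariant implies that all neighbors of the region lie in the front.

To *advance* on a track, we eliminate its front vertex $v$ and replace it in the front by the next vertex of the track outside $I$. If the invariant holds afterwards, then the component of $v$ among the eliminated vertices lies in the region, and all its neighbors lie in the front. So $v$ has cost at most 4.

Process the rungs of each wheel in the order of their creation. When we come to a rung $xy$, both ends of every earlier rung will lie in the region or the front, and no end of $xy$ or of a later rung will lie in the region. So on each of the two tracks, the front vertex is the end of this rung or its predecessor. Since $I$ is independent, we may assume $x\notin I$. We take two steps.

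1. If $x$ is not in the front, advance on its track. Now $x$ is in the front.
2. If $y$ is not in the front, advance on its track. Now $y$ is in the front if $y\notin I$, and in the region otherwise.

The vertices that enter the region are rim vertices, ends of earlier rungs, and possibly $y$, whose partner $x$ is already in the front. So the condition on rungs is preserved, and so are the assumptions needed for the next rung.

These advances never eliminate the last vertex of an arm. A front leaves its own arm only if the last vertex of that arm is in $I$, and it then stops at the last vertex of the opposite arm. Hence no wheel eliminates a front vertex of another wheel.

When all rungs have been processed, the two front vertices on each track are equal or adjacent. If they are adjacent, advance one of them to the other. This also preserves the invariant.

Now exactly one vertex survives on each track, and every eliminated vertex lies in a region. If two survivors are adjacent, or are joined by a path through eliminated vertices, then their tracks share a wheel and are adjacent in $M$. Eliminating the survivors in an optimal order for $M$ therefore contributes at most $\mu(M)$. The total is at most
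$$|I|\,\varphi(3)+\big(|V(G)|-|V(M)|-|I|\big)\varphi(4)+\mu(M).\qquad∎$$

Let $G_0$ be the expansion of $\Gamma$ without rungs. Applying Proposition 5.4 to both $G$ and $G_0$, the unknown term $\mu(M)$ cancels:
$$\mu(G)-\mu(G_0)=\varphi(4)\,|L|-\big(\varphi(4)-\varphi(3)\big)\,\alpha(G[L]).\tag{1}$$

**Encoding a formula.** It remains to make $\alpha(G[L])$ hard to compute. We use the familiar representation of variables and clauses by cycles. By unit propagation we may assume that every clause contains two or three literals, on distinct variables, and that every variable occurs. This preprocessing keeps the incidence graph planar.

**Proposition 5.5.** *Given a 3-CNF formula $\psi$ with $N$ variables and clauses in total, one can compute in polynomial time two expansions $G$ and $G_0$ on $O(N)$ vertices, and an integer $r$, such that $\psi$ is satisfiable if and only if $\mu(G)-\mu(G_0)=r$. If the incidence graph of $\psi$ is planar, then so are $G$ and $G_0$.*

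*Proof.* Take the incidence graph of $\psi$, with a cyclic order of the edges at each vertex. In the planar case, use the clockwise orders of a plane embedding. Whenever two cyclically consecutive edges at a variable are occurrences of the same sign, insert between them an edge to a new *dummy* vertex. An edge that is alone at its variable counts as consecutive to itself. Call all edges present so far *active*.

Now add $O(N)$ *passive* edges to obtain a simple 2-connected graph $Q$, keeping the cyclic orders of the active edges. In the planar case, extend the embedding to a maximal plane graph. In the general case, add the missing edges of a cycle through all vertices.

Let $\Gamma$ be the medial multigraph of $Q$. Its vertex set is $E(Q)$, and for each $q\in V(Q)$ it has a cycle through the edges at $q$ in their cyclic order. This cycle is a pair of parallel edges if $q$ has degree 2. So $\Gamma$ is loopless and 4-regular.

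It is also 4-edge-connected. Indeed, split $E(Q)$ into two non-empty parts. As $Q$ is 2-connected, at least two of its vertices are incident with both parts, and the cycle of each such vertex crosses the cut at least twice.

At a vertex $uv$ of $\Gamma$, give the numbers 1 and 2 to the incoming and outgoing edges of the cycle of $u$. Give the numbers 3 and 4 to the incoming and outgoing edges of the cycle of $v$. In the planar case, this numbering follows the cyclic order in the standard plane drawing of the medial graph.

At every wheel, add the rungs $a_1a_2$ and $a_3a_4$, where the subscript indicates the arm. At the wheel of an active edge, then add a third rung $b_2b_3$, and call its ends *ports*. This defines $G$. Let $G_0$ be the expansion of $\Gamma$ without rungs.

The graph $G[L]$ consists of disjoint cycles $C_q$ for $q\in V(Q)$, together with the edges $b_2b_3$. At the wheel of $uv$, the cycle $C_u$ passes through $a_1,a_2$, followed by $b_2$ if it exists. The cycle $C_v$ passes through $b_3$ if it exists, followed by $a_3,a_4$. Hence $C_q$ has one port for each active edge at $q$, and between consecutive ports there is an even number of vertices.

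Call an independent set of $C_q$ *full* if it has the largest possible size $\lfloor|C_q|/2\rfloor$. The three kinds of cycles behave as follows.

- **A variable.** The number of ports is even, so $C_q$ is an even cycle and its full sets are its two color classes. Consecutive ports have different colors. Thanks to the dummies, the ports of positive occurrences lie in one class and those of negative occurrences lie in the other.
- **A clause.** There are two or three ports. Let $2s$ be the number of other vertices. Full sets have size $s+1$, so each contains a port. For every port, some full set contains this port and no other: take half of each path between ports, avoiding the neighbors of the chosen port.
- **A dummy.** There is one port, and some full set avoids it.

Let $a=\sum_q\lfloor|C_q|/2\rfloor$. Clearly $\alpha(G[L])\le a$.

**Claim.** *The formula $\psi$ is satisfiable if and only if $\alpha(G[L])=a$.*

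*Proof of the claim.* Suppose we have a satisfying assignment. For each variable, take the color class that avoids the ports of its true occurrences. For each clause, take a full set whose only port belongs to a true literal. For each dummy, take a full set without the port. The union is independent and has size $a$.

Conversely, an independent set of size $a$ is full on every cycle. Set each variable so that the occurrences with ports in its unused color class are true. Each clause cycle has a selected port. The adjacent port on the variable cycle is then not selected, so the corresponding literal is true. ◁

By (1), we can take $r=\varphi(4)|L|-(\varphi(4)-\varphi(3))a$. Each wheel accounts for at most 11 vertices, so both graphs have $O(N)$ vertices. ∎

**Grid graphs.** To move the construction into the grid, we subdivide edges.

**Lemma 5.6.** *If $G'$ is obtained from a 2-connected graph $G$ by subdividing edges with $s$ new vertices in total, then $\mu(G')=\mu(G)+s\,\varphi(2)$.*

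*Proof.* Eliminating the new vertices first gives the upper bound.

For the lower bound, let $H=G'_\sigma$ for an optimal ordering $\sigma$. Group the new vertices of each edge of $G$ with one endpoint of that edge. This partitions $V(G')$ into connected sets indexed by $V(G)$. Take a perfect ordering of $H$ that ends with an edge of $G'$ joining two different parts. The leaders contribute at least $\mu(G)$ by Lemma 5.3. The last two vertices are leaders, and every other vertex has cost at least 2, because $G'$ is 2-connected. ∎

*Proof of Theorem 1.2.* Satisfiability of 3-CNF formulas with planar incidence graphs is NP-hard [18]. By Proposition 5.5, it can be decided from the values of $\mu$ on two planar graphs of maximum degree 4. Taking $\varphi(d)=d$ gives Minimum Fill-In, and taking $\varphi(d)=(d+1)^2$ gives the operation count.

A planar graph of maximum degree 4 has a crossing-free drawing with vertices at grid points and edges along grid lines. Such a drawing has polynomial size and can be found in polynomial time [23]. After scaling it by a factor of two, the grid points on the drawing induce a subdivision of the graph. Expansions are 2-connected by Lemma 5.2, so Lemma 5.6 recovers their optima from those of the two grid graphs. ∎

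*Proof of Theorem 1.3.* Under ETH, 3-SAT with $N$ variables and clauses cannot be solved in time $2^{o(N)}$ [14]. Its planar version cannot be solved in time $2^{o(\sqrt N)}$, since the reduction in [18] is quadratic; see [10, Chapter 14]. Proposition 5.5 produces graphs on $O(N)$ vertices, which gives parts 1 and 2.

The remaining bounds follow from part 2, because $\mathrm{tw}<n$ and the optimum can be found by testing all values $p\le\binom n2$. ∎

## 6 Conclusion and open problems

We have shown that Minimum Fill-In is solvable in linear time for every fixed treewidth, and is NP-hard on induced subgraphs of the square grid. The dependence on treewidth lies between $2^{\Omega(\mathrm{tw})}$, under ETH, and $2^{O(\mathrm{tw}^5)}$. Is it single-exponential, as it is for Chordal Vertex Deletion [24]? For the number $p$ of inserted edges, the remaining gap is between $2^{\Omega(\sqrt p)}$ and $2^{O(\sqrt p\log p)}$.

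Our reduction never learns the value $\mu(M)$. It is open whether the planar problem is NP-complete under many-one reductions, and whether it stays hard for maximum degree 3. Finally, the gap in our reduction can be a single edge, so it does not exclude a polynomial-time approximation scheme on planar graphs.

## References

1. A. Agrawal, P. Klein, R. Ravi. Cutting down on fill using nested dissection: provably good elimination orderings. In *Graph Theory and Sparse Matrix Computation*, Springer, 1993.
2. P. Bellenbaum, R. Diestel. Two short proofs concerning tree-decompositions. *Combin. Probab. Comput.* 11, 2002.
3. J. R. S. Blair, B. Peyton. An introduction to chordal graphs and clique trees. In *Graph Theory and Sparse Matrix Computation*, Springer, 1993.
4. I. Bliznets, M. Cygan, P. Komosa, L. Mach, M. Pilipczuk. Lower bounds for the parameterized complexity of Minimum Fill-In and other completion problems. SODA 2016.
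5. H. L. Bodlaender, T. Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. *J. Algorithms* 21, 1996.
6. H. L. Bodlaender, A. M. C. A. Koster. Safe separators for treewidth. *Discrete Math.* 306, 2006.
7. M. Bojańczyk, M. Pilipczuk. Optimizing tree decompositions in MSO. *Log. Methods Comput. Sci.* 18(1), 2022.
8. V. Bouchitté, I. Todinca. Listing all potential maximal cliques of a graph. *Theoret. Comput. Sci.* 276, 2002.
9. Y. Cao, R. B. Sandeep. Minimum fill-in: inapproximability and almost tight lower bounds. SODA 2017. arXiv:1606.08141.
10. M. Cygan, F. V. Fomin, Ł. Kowalik, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, S. Saurabh. *Parameterized Algorithms*. Springer, 2015.
11. F. V. Fomin, G. Philip, Y. Villanger. Minimum fill-in of sparse graphs: kernelization and approximation. *Algorithmica* 71, 2015.
12. F. V. Fomin, Y. Villanger. Subexponential parameterized algorithm for minimum fill-in. *SIAM J. Comput.* 42, 2013.
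13. A. George. Nested dissection of a regular finite element mesh. *SIAM J. Numer. Anal.* 10, 1973.
14. R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *J. Comput. System Sci.* 63, 2001.
15. B. M. P. Jansen, J. J. H. de Kroon, M. Włodarczyk. Vertex deletion parameterized by elimination distance and even less. STOC 2021. Full version: arXiv:2103.09715.
16. H. Kaplan, R. Shamir, R. E. Tarjan. Tractability of parameterized completion problems on chordal, strongly chordal, and proper interval graphs. *SIAM J. Comput.* 28, 1999.
17. T. Korhonen. A single-exponential time 2-approximation algorithm for treewidth. FOCS 2021.
18. D. Lichtenstein. Planar formulae and their uses. *SIAM J. Comput.* 11, 1982.
19. R. J. Lipton, D. J. Rose, R. E. Tarjan. Generalized nested dissection. *SIAM J. Numer. Anal.* 16, 1979.
20. R. Luce, E. G. Ng. On the minimum FLOPs problem in the sparse Cholesky factorization. *SIAM J. Matrix Anal. Appl.* 35, 2014.
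21. A. Natanzon, R. Shamir, R. Sharan. A polynomial approximation algorithm for the minimum fill-in problem. *SIAM J. Comput.* 30, 2000.
22. D. J. Rose, R. E. Tarjan, G. S. Lueker. Algorithmic aspects of vertex elimination on graphs. *SIAM J. Comput.* 5, 1976.
23. R. Tamassia, I. G. Tollis. Planar grid embedding in linear time. *IEEE Trans. Circuits Systems* 36, 1989.
24. M. Włodarczyk. Tight bounds for Chordal/Interval Vertex Deletion parameterized by treewidth. ICALP 2023. arXiv:2305.03440.
25. M. Yannakakis. Computing the minimum fill-in is NP-complete. *SIAM J. Algebraic Discrete Methods* 2, 1981.
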